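# An Aldous–Hoover theorem over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We represent every random array indexed by tuples in an infinite-dimensional vector space over a finite field whose law is invariant under the linear or affine group. Each such array is a function of independent variables attached to subspaces. The uniform variables of the Aldous–Hoover theorem are replaced by Haar elements of an explicit product of free pro-$p$ groups. Equivalently, one explicit probability-preserving action of the infinite general linear group has all others as factors.

## 1. Introduction

Let $\mathbb F$ be a finite field of characteristic $p$, let $V$ be an $\mathbb F$-vector space of countably infinite dimension, and let $G=GL(V)$. Subspaces are finite-dimensional unless stated otherwise.

The Aldous–Hoover–Kallenberg theorem [K] represents a permutation-invariant array as a function of independent variables attached to the subsets of each index. Austin [A1] showed that no such representation exists for the isometry group of the infinite cube. In §5.3 he proposed the affine group as a setting where a structure theory should exist, because of its role in arithmetic combinatorics.

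The best previous results are the following.

- Candela, González-Sánchez and Szegedy [CGS] represented affine-invariant arrays indexed by the *points* of $V$, for $\mathbb F=\mathbb F_2$. They use nilspaces and obtain an abelian model. Limit objects for functions of one variable on $\mathbb F_p^n$ were studied in [HHH].
- Ackerman [Ac] and Crane–Towsner [CT] extended Aldous–Hoover to other automorphism groups, under amalgamation hypotheses that exclude vector spaces.
- For arrays indexed by tuples or subspaces, Jahel and Tsankov [JT] proved a pairwise conditional independence property. The invariant measures are also known to form a Bauer simplex; see Ibarlucía [I].

To my knowledge, no representation was known even for pairs of vectors. New structure appears there. For example, attach an independent random linear functional $\ell_L$ to each line $L$, and put
$$X_{a,b}=\ell_{\langle a\rangle}(b)+\ell_{\langle b\rangle}(a)+\ell_{\langle a+b\rangle}(a).$$
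Such structure is detected by directional Gowers norms, whose inverse theory is known only in special cases [A2, M, TZ].

### Results

For a finite-dimensional space $W$, let $K_N(W)$ be the free pro-$p$ group on the finite set $[N]\times\operatorname{Hom}(W,\mathbb F^N)$. Put
$$K(W)=\prod_{N\ge1}K_N(W)^{\mathbb N},\qquad K(V)=\varprojlim_{W\subset V}K(W).$$
A linear map $x:W\to W'$ induces a homomorphism $x^*:K(W')\to K(W)$. For inclusions we write $g|_W$.

Let $Y_\infty=(g_U)_U$ be a family of independent Haar elements of $K(V)$, one for each subspace $U$, including $U=0$. Let $Y_j=(g_U)_{\dim U\le j}$. The group $G$ acts both on the indices $U$ and on $K(V)$.

**Theorem 1.** *Let $(X_x)$ be an array with values in a standard Borel space, indexed by the injective linear maps $x:\mathbb F^k\to V$, $k\ge0$. Its law is $G$-invariant if and only if there are Borel functions $f_k$ with*
$$(X_x)_x\ \overset{d}{=}\ \Big(f_k\big((x^*g_{x(A)})_{A\le\mathbb F^k}\big)\Big)_x .$$
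*The ergodic laws are exactly those obtained when $g_0$ is instead Haar on $\ker(K(V)\to K(0))$. Every continuous action of $G$ on a standard probability space is a factor of $Y_\infty$.*

**Corollary 2.** *Let $\mathbf A\subset V$ be an affine hyperplane missing $0$. An array indexed by the affinely independent tuples of $\mathbf A$ is affine-invariant if and only if it has the law of the restriction to $\mathbf A$ of an array in Theorem 1.*

This answers Austin's question for all finite fields and all arities.

We also obtain an inverse theorem for directional seminorms of arrays. Let $\Lambda=(U_1,\dots,U_r)$ be a list of subspaces of $W$. A *generic cube* is a family
$$x_\omega=x+\textstyle\sum_i\omega_ih_i,\qquad \omega\in\{0,1\}^r,$$
where $x:W\to V$ and $h_i:W/U_i\to V$ are injective with independent images. For a bounded complex array $f$ with invariant law, put
$$\Delta_\Lambda f=\prod_\omega\mathcal C^{|\omega|}f(x_\omega),\qquad \|f\|_\Lambda^{2^r}=\mathbb E\,\Delta_\Lambda f,$$
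where $\mathcal C$ is complex conjugation. Write $e(t)=e^{2\pi it/p}$ for $t\in\mathbb F_p$.

**Corollary 3.** *If $\|f\|_\Lambda>0$, then $f$ has an invariant coupling with random functions $P_i:\operatorname{Hom}(W,V)\to\mathbb F_p$ such that each $P_i$ is polynomial of bounded degree on the cosets of $\operatorname{Hom}(W/U_i,V)$, and $\mathbb E f(x)\prod_ie(P_i(x))\neq0$.*

Corollary 3 concerns infinite arrays, and I do not claim its finitary analogue. Nor does this paper describe the measures that are invariant only under the isometries of the cube.

**Outline.** Section 3 shows that invariant linear equations can be solved inside the model. Section 4 uses this to absorb random polynomials into the model. Sections 5 and 6 describe the directional characteristic factors. Section 7 completes an induction on the dimension of the subspaces to which data are attached.

## 2. Preliminaries

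### Systems

Let $G_B$ be the pointwise stabilizer of a subspace $B$. A *$G_B$-system* is a probability space with a measure-preserving action of $G_B$ on its measure algebra, generated by the $\sigma$-algebras $\mathcal F_W$ of $G_W$-invariant events, $W\supseteq B$. This condition is continuity of the action. Systems are separable unless we explicitly adjoin uncountably many variables.

A variable is *local* if it is measurable for some $\mathcal F_W$. Its translates form an array $f(x)$, indexed by the embeddings $x:W\to V$ that fix $B$. Conditional expectation on $\mathcal F_W$ preserves every factor.

We use two operations freely.

- *Amalgamation.* Countably many extensions of a common factor embed in their relatively independent product.
- *Adding constants.* An invariant law is determined by its finite-dimensional marginals. So a system $X$ has a version $X(V\oplus C)$ for any vector space $C$. Letting $G_B$ fix $C$ makes this an extension of $X$.

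**Lemma 4** (see [JT]). *$\mathcal F_W$ and $\mathcal F_{W'}$ are conditionally independent over $\mathcal F_{W\cap W'}$.*

*Proof.* Let $U=W\cap W'$ and $f\in L^2(\mathcal F_W)$. Choose $\gamma_n\in G_U$ with the spaces $\gamma_nW$ independent modulo $U$. For $S\supseteq U$ and $\varphi\in L^2(\mathcal F_S)$, the number $\langle\gamma f,\varphi\rangle$ is the same for all $\gamma\in G_U$ with $\gamma W\cap S=U$. These include all but finitely many $\gamma_n$. So $\gamma_nf$ has a weak limit independent of the chosen sequence. The limit is $G_U$-invariant, hence equals $\mathbb E(f\mid\mathcal F_U)$. Now take $S=W'$ and $\gamma=1$. ∎

The lemma extends to infinite-dimensional subspaces by martingale convergence.

### Properties of $K$

A *finite-level quotient* of a power of $K$ keeps finitely many factors $K_N$ and divides each by a fixed term of its lower $p$-central series. It is functorial in $W$ and finite for each $W$.

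**(K1)** *In $Y_j$, the $\sigma$-algebra $\mathcal F_W$ is generated by the $g_U|_W$ with $U\subseteq W$. The same holds for products and finite-level quotients.*

Let $\pi,\pi',\pi_0$ be compatible projections of $W+W'$ onto $W$, $W'$ and $W\cap W'$. If $a\in K(W)$ and $b\in K(W')$ have common restriction $c$, then $\pi^*a\,(\pi_0^*c)^{-1}\pi'^*b$ extends both. Hence the stated $\sigma$-algebras $\mathcal G_W$ satisfy Lemma 4. An $\mathcal F_W$-measurable function close to $L^2(\mathcal G_S)$ is equally close to $L^2(\mathcal G_{\gamma S})$ for $\gamma\in G_W$. Taking $S\cap\gamma S=W$ proves the claim.

**(K2)** *The $G$-module of locally constant $\mathbb F_p$-valued functions on a power of $K(V)$ is a direct sum of modules of locally constant functions on spaces $\operatorname{Hom}(V,\mathbb F^m)$.*

The Magnus map $s\mapsto1+X_s$ identifies the completed group algebra of the free pro-$p$ group on a finite set $\Sigma$ with $\mathbb F_p\langle\langle X_s\rangle\rangle$ [S, I.1.5]. This is natural in $\Sigma$. The continuous dual is $\bigoplus_n\mathbb F_p^{\Sigma^n}$. Taking tensor products gives (K2). This property is the reason for using free groups.

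**(K3)** *From a Haar element of $K(V)$ one can read off, equivariantly, an invariant uniform variable, uniform linear maps $V\to\mathbb F^m$, a random ordering of $V$, and a Haar element of $K(V\oplus C)$ for finite-dimensional $C$.*

For the first three, use $g|_0$, the homomorphisms $(l,\xi)\mapsto\xi$, and the lexicographic order given by a uniform map $V\to\mathbb F^{\mathbb N}$. For the last, the alphabet of $K_N(V\oplus C)$ is a quotient of that of $K_{N'}(V)$ for large $N'$.

Finally, let $g\in K(V)$ and $h\in K(V\oplus C)$ be independent Haar elements, and let $\pi:V\oplus C\to V$ be the projection. Then
$$\tilde g=\pi^*\big(g\,(h|_V)^{-1}\big)\,h \tag{1}$$
is Haar and satisfies $\tilde g|_V=g$. The same formula works in finite-level quotients.

### The relative theorem

A map of abelian groups is *polynomial of degree $\le d$* if all its $(d+1)$-fold differences vanish. Composites of polynomial maps are polynomial, of degree at most the product of the degrees.

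An *array of type $j$* in a $G$-system is an equivariant family $T(a;x)\in\mathbb F_p$, with $a\in V^j$ and $x\in V^s$, that is polynomial in $x$ of bounded degree. We allow $s=0$. Lower types are special cases of higher ones. By (K2), $Y_j$ is generated by arrays of type $j$, namely $F(x^*g_{\langle a\rangle})$ with $F$ locally constant.

An *enlargement* of a copy $Y$ of $Y_j$ is a pair $Y\times Y'$, in an extension of the ambient system, where $Y'$ is another copy independent of $Y$. Since $K^{\mathbb N}\cong K$, an enlargement is again a copy of $Y_j$. Countably many successive enlargements form an enlargement.

**Theorem 5.** *Let a $G$-system contain a copy $Y$ of $Y_j$. Every countable family of arrays of type $j$ in the system is measurable with respect to an enlargement of $Y$.*

*Deduction of Theorem 1 and Corollary 2.* Every system is generated by countably many arrays with $s=0$, of various types. At stage $k$, adjoin independent variables $g_U$ for $\dim U=k$, and enlarge the resulting copy of $Y_k$ to absorb the generators of type $k$. The union is a copy of $Y_\infty$ containing the system. Now (K1) gives the formula. Its converse is clear.

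By (K1), the invariant events are generated by $g_0|_0$. The map $K(V)\to K(0)$ splits equivariantly, so conditioning on $g_0|_0$ gives the ergodic statement.

For Corollary 2, transport an affine-invariant law from $\mathbf A$ to $V$. It is then $G$-invariant, and its restriction to $\mathbf A$ is the original law. Conversely, affine automorphisms of $\mathbf A$ extend linearly to $V$. ∎

## 3. Solving invariant linear equations

Fix $B$. *Modules* are $G_B$-modules over $\mathbb Z$ or $\mathbb F_p$ in which every element is fixed by some $G_W$. Ext groups are taken in the corresponding category.

Finitely generated modules are noetherian. For $B=0$ this follows from the noetherianity of VI-modules over noetherian rings [PS, SS]. The general case follows by inducing from $G_B$ to $G$.

A *permutation module* has as basis a finite union of orbits $G_B/G_W$, with $W\supseteq B$. A basis element $x$ has stabilizer $G_{\langle x\rangle}$ for a unique subspace $\langle x\rangle$. A map of permutation modules sends $x$ to a combination of elements $y$ with $\langle y\rangle\subseteq\langle x\rangle$. By noetherianity, a finitely generated module $M$ has resolutions by permutation modules. Every class in $\operatorname{Ext}^n(M,E)$ is represented by a cocycle on one of them.

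For $U\not\subseteq B$, put
$$M^{(U)}=\sum_{W\supseteq B,\ W\not\supseteq U}M^{G_W}.$$
Call a finitely generated module $M$ *polynomial* if $M^{(U)}=M$ for all such $U$.

Write $\mathfrak i$ for an augmentation ideal. The module $\mathbb Z[V^s]/\mathfrak i^t$ is polynomial. Indeed, in it $[x]=\sum_{\omega\ne0}\pm[x+\sum_{i\le t}\omega_ih_i]$, and the $h_i$ can be chosen independent of $B$, $U$ and $x$.

**Lemma 6.** *The functor $M\mapsto M/M^{(U)}$ is exact, so subquotients of polynomial modules are polynomial. If $M$ is polynomial, then*
$$\operatorname{Ext}^n\Big(M,\bigoplus_{U\not\subseteq B}E\Big)=0$$
*for every module $E$ and all $n\ge0$. Here $G_B$ acts on $E$ and permutes the summands.*

*Proof.* If an element is $G_W$-fixed, its image in $\bigoplus_UE$ has finite $G_W$-invariant support. It is therefore supported on subspaces of $W$. This gives
$$\operatorname{Hom}\Big(M,\bigoplus_UE\Big)=\operatorname{Hom}\Big(\bigoplus_UM/M^{(U)},E\Big),$$
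and right exactness follows.

Let $N\subseteq M$ and $m=\sum m_i\in N$, where $m_i$ is $G_{W_i}$-fixed and $U\not\subseteq W_i$. Put $S=U+\sum W_i$. Choose vectors $h_i$ independent modulo $S$. Choose functionals $\lambda_i$ vanishing on $W_i$ and on all the $h$'s, but not on $U$. The transvections $\tau_i=1+\lambda_i\otimes h_i$ commute, and $\prod_i(1-\tau_i)m=0$. So $m$ is a signed sum of elements $\tau m$, where $\tau$ is a nonempty product of distinct $\tau_i$. Each such $\tau$ has $U\not\subseteq\tau S$. Thus $m\in N^{(U)}$, which proves exactness.

The exact functor $E\mapsto\bigoplus_UE$ therefore preserves injectives. Apply it to an injective resolution of $E$ to get the last assertion. ∎

Let $\operatorname{Loc}(X,A)$ be the module of local $A$-valued variables of $X$, and let $\mathbb T=\mathbb R/\mathbb Z$.

**Proposition 7.** *Let $\mathbf Y$ be a product of $\aleph_1$ copies of $Y_j$, and let $n\ge1$.*

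(a) *$\operatorname{Ext}^n(M,\operatorname{Loc}(\mathbf Y,\mathbb F_p))=0$ for every polynomial module $M$ over $\mathbb F_p$.*

(b) *$\operatorname{Ext}^n(\mathbb Z[V^s]/\mathfrak i^t,\operatorname{Loc}(\mathbf Y,\mathbb T))=0$.*

*Proof.* Let $Z=K(V)^{\aleph_1}$. Let $\Xi$ consist of $\aleph_1$ independent Haar elements at each *site* $U\not\subseteq B$. As a $G_B$-system, $\mathbf Y\cong Z\times\Xi_j$, where $\Xi_j$ uses only the sites of dimension at most $j$. Below, $Z'$ is $Z$ or a finite-level quotient of $Z$. Countably many variables use only countably many copies, and we call the remaining copies *fresh*.

**Step 1: the sites can be erased.** *For polynomial $M$ and $A=\mathbb F_p$ or $\mathbb T$, the inclusion $\operatorname{Loc}(Z',A)\to\operatorname{Loc}(Z'\times\Xi,A)$ induces isomorphisms on $\operatorname{Ext}^*(M,\cdot)$. The same holds for $\Xi_j$.*

Put $E_a=\operatorname{Loc}(Z'\times\Xi^a,A)$. An injection between the sets indexing the copies induces a map $E_a\to E_b$. Let $\alpha,\beta$ be two such maps.

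Give the sites distinct random times, using (K3). For $u\in E_a$, pass from $\alpha u$ to $\beta u$ by changing the injection one site at a time, in time order. Let $u_U$ be the increment at site $U$. If $u$ is $\mathcal F_W$-measurable, only sites $U\subseteq W$ contribute. Each of the finitely many intermediate substitutions preserves measure, so the increments are well defined.

Thus $\beta-\alpha$ factors through the module map $u\mapsto(u_U)\in\bigoplus_UE_b$. By Lemma 6, $\alpha$ and $\beta$ agree on Ext. For $a,b\ge1$ we may take one of the injections to be a bijection, so all of them induce the same isomorphism.

The Čech complex $0\to E_0\to E_1\to E_2\to\cdots$ is exact, by (K1) and Fubini. On $\operatorname{Ext}^n(M,E_a)$, $a\ge1$, its differentials are alternately zero and isomorphisms, starting with zero. The spectral sequence of this resolution gives the claim.

**Step 2: cones.** Let $U\supseteq B$, and let $Q_\bullet$ be an exact, bounded-below complex of permutation $G_U$-modules. An $n$-cochain is an equivariant map $\sigma:Q_n\to\operatorname{Loc}(Z'\times\Xi,A)$. Put
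$$\|\sigma\|=\sum_x\mathbb P(\sigma(x)\ne0\mid\mathcal F_B),$$
summing over orbit representatives of the basis.

*If $U\ne B$, every $n$-cochain $\sigma$ admits an $(n-1)$-cochain $\tau$ with*
$$\|\tau\|\lesssim\|\sigma\|,\qquad\|\sigma-d\tau\|\lesssim\|d\sigma\|. \tag{2}$$
*If $U=B$ and $Z'=Z$, every cocycle is a coboundary.* Implied constants depend only on the complex and the degree.

For a large enough finite-dimensional $C$, the inclusion $Q_\bullet(V)\to Q_\bullet(V\oplus C)$ has a $G_U$-equivariant null-homotopy $\eta$ through degree $n$. Construct it inductively on orbit representatives $x$. Exactness supplies a filling of $x-\eta\partial x$. An automorphism fixing $\langle x\rangle$ and the earlier constants moves the new vectors of this filling to new constants.

In the system on $V\oplus C$ we then have $\sigma=d(\sigma\eta)+(d\sigma)\eta$. It remains to realize that system, for the copies used by $\sigma$, inside $Z'\times\Xi$. The realization must be $G_U$-equivariant and extend the given variables.

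For a site $U'\subset V\oplus C$, produce its Haar elements of $K(V\oplus C)$ from fresh copies at the site $S=U+\pi(U')$. Only finitely many $U'$ give the same $S$. Assign distinct copies to them using a fresh random ordering of $S$. If $U'\subset V$, apply (1) to match the given variables. Extend the coordinates of $Z'$ by (1), using fresh copies at the site $U$. When $U=B$, fresh coordinates of $Z$ play the role of the site $B$. Now $\tau=\sigma\eta$ has the required properties.

**Step 3: small cocycles.** *Let $P_\bullet$ be a permutation resolution of a polynomial module $M$ over $\mathbb F_p$, and let $n\geq1$. There is $\theta_0>0$ such that every $n$-cocycle $\rho$ on $Z'\times\Xi$ with $\|\rho\|<\theta_0$ almost surely equals $d\tau$, with $\|\tau\|\lesssim\|\rho\|$. The constants do not depend on $Z'$.*

We adapt the heavy-face method of [EK]. For $U\supseteq B$, let
$$|\rho|_U=\sum_x\mathbb P(\rho(x)\ne0\mid\mathcal F_U),$$
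summing over representatives of the $G_U$-orbits with $\langle x\rangle\supseteq U$. Call $\dim U/B$ the *height* of $U$. Let $s$ be the largest height of a space $\langle x\rangle$ in degree $n$. Put $\theta_s=1$ and $\theta_{i-1}=c\theta_i^2$, with $c$ small.

A space $U$ of height $i\le s$ is *heavy* if $|\rho|_U\ge\theta_i$. It is *active* if it is a minimal heavy space. The space $B$ is not heavy. If $\rho(x)\ne0$, then $\langle x\rangle$ is heavy, so it contains an active space. For $B\subseteq U'\subseteq U$, Markov's inequality gives
$$\mathbb P(U\text{ heavy}\mid\mathcal F_{U'})\lesssim|\rho|_{U'}/\theta_i. \tag{3}$$

Let $U$ have height $i\ge1$. The complex $P_\bullet/P_\bullet^{(U)}$ has as basis those $x$ with $\langle x\rangle\supseteq U$. It is exact by Lemma 6. On it, consider $\sigma_U=1_{\{U\text{ active}\}}\rho$.

Since $d\rho=0$, each value of $d\sigma_U$ is, on this event, a combination of values $\rho(x)$ with $\langle x\rangle\not\supseteq U$. For such $x$ and active $U$, Lemma 4 gives
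$$\mathbb P(\rho(x)\ne0\mid\mathcal F_U)\le|\rho|_{U\cap\langle x\rangle}<\theta_{i-1}.$$
By (2) and (3), there is $\tau_U$, vanishing unless $U$ is active, with
$$\|\tau_U\|\lesssim\|\rho\|,\qquad\|\sigma_U-d\tau_U\|\lesssim\frac{\theta_{i-1}}{\theta_i}\|\rho\|. \tag{4}$$

Choose $\tau_U$ for one $U$ of each height and transport it to the others. A fresh random ordering at each $U$ selects among the finitely many identifications. This makes the family equivariant and changes (4) only by constant factors. Extend each $\tau_U$ by zero and put $\tau=\sum_U\tau_U$, a finite sum at each basis element.

Consider $(\rho-d\tau)(x)$. It vanishes if $\langle x\rangle$ contains no active space. If $\langle x\rangle$ contains exactly one, then (4) applies. Finally, let $U,U'\subseteq\langle x\rangle$ be incomparable, of heights $i\le i'$. If $U$ is active, then $U\cap U'$ is not heavy. Lemma 4 and (3) give
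$$\mathbb P(U,U'\text{ active}\mid\mathcal F_B)\lesssim\frac{\|\rho\|}{\theta_i}\cdot\frac{\theta_{i-1}}{\theta_{i'}}\le c\|\rho\|.$$
For small $c$ we obtain $\|\rho-d\tau\|\le\|\rho\|/2$. Iterate. The corrections are summable by Borel–Cantelli.

**Step 4: conclusion.** By Step 1, we may replace $\mathbf Y$ by $Z\times\Xi$. Step 2 with $U=B$, applied to augmented resolutions, shows that permutation modules have no higher Ext into $\operatorname{Loc}(Z\times\Xi,A)$. So any permutation resolution computes these Ext groups.

Let $A=\mathbb F_p$. A cocycle that is a limit in probability of coboundaries is a coboundary. Indeed, Step 3 gives primitives on invariant events of probability tending to one, and these can be patched.

*First let $\rho$ be a cocycle whose values are locally constant functions on $Z$.* Read a uniform map $\varphi:V\to\mathbb F^{m'}$ from a fresh coordinate. We construct $\tau$ with $d\tau(x)=\rho(x)$ whenever $\varphi$ is injective on $\langle x\rangle$. Letting $m'\to\infty$ then shows that $\rho$ is a coboundary.

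By (K2), we may assume for this construction that the values of $\rho$ are functions of $\xi\in\operatorname{Hom}(V,\mathbb F^m)$. For each fixed $\xi$, exactness gives a linear functional $\tau_\xi$ on $P_{n-1}$ with $\tau_\xi\partial=\rho(\cdot)(\xi)$. For each injection $\beta:B\to\mathbb F^{m+m'}$, choose an embedding $\epsilon_\beta:\mathbb F^{m+m'}\to V$ with $\epsilon_\beta\beta=\mathrm{id}_B$. Choose $\xi_\beta$ so that $\xi_\beta\epsilon_\beta$ is the projection to $\mathbb F^m$.

If $\psi=(\xi,\varphi)$ is injective on $\langle y\rangle$, put $\beta=\psi|_B$ and
$$\tau(y)=\tau_{\xi_\beta}(\epsilon_\beta\psi\,y).$$
Otherwise put $\tau(y)=0$. This is equivariant. When $\psi$ is injective on $\langle x\rangle$,
$$d\tau(x)=\rho(\epsilon_\beta\psi\,x)(\xi_\beta)=\rho(x)(\xi).$$

*Now let $\rho$ be any cocycle.* By (K1), approximate it by a cochain $\sigma$ on $Z'\times\Xi$, with $Z'$ of finite level. Then $\mathbb E\|d\sigma\|$ is small. Set $\sigma=0$ on the unlikely invariant event where $d\sigma$ is too large for Step 3. That step gives $d\sigma=d\tau$, with $\tau$ a small cochain on $Z'\times\Xi$.

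So $\sigma-\tau$ is a cocycle on $Z'\times\Xi$ close to $\rho$. By Step 1, its class comes from $\operatorname{Loc}(Z',\mathbb F_p)$, which consists of locally constant functions on $Z$. By the previous case, this class vanishes on $Z\times\Xi$. Hence $\rho$ is a limit of coboundaries. This proves (a).

For (b), filter $\mathbb Z[V^s]/\mathfrak i^t$ by powers of $\mathfrak i$. One quotient is the permutation module $\mathbb Z$. The others are polynomial modules $M$ over $\mathbb F_p$. The module $\operatorname{Loc}(\mathbf Y,\mathbb T)$ and all injective modules over $\mathbb Z$ are $p$-divisible. So taking $p$-torsion in an injective resolution gives
$$\operatorname{Ext}^n_{\mathbb Z}(M,\operatorname{Loc}(\mathbf Y,\mathbb T))=\operatorname{Ext}^n_{\mathbb F_p}(M,\operatorname{Loc}(\mathbf Y,\mathbb F_p))=0.\qquad∎$$

## 4. Absorbing random polynomials

**Lemma 8.** *Let $A$ be a closed $G_B$-invariant group of polynomials $V^s\to\mathbb F_p$ of degree at most $d$. There is a continuous equivariant surjective homomorphism $K(V)\to A$.*

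*Proof.* Let $P\in A$, and let $\varphi:V\to V$ be linear and fix $B$. On a subspace $S\supseteq B$,
$$P\circ\varphi=\sum_{\omega\ne0}\pm P\circ\Big(\varphi+\sum_{i=0}^d\omega_ih_i\Big)$$
for any $h_i:S/B\to V$. For generic $h_i$, the maps on the right are injective on $S$. Since $A$ is closed and invariant, $P\circ\varphi\in A$.

Choose a basis of a complement of $B$ in $S$. Let $\pi_D$ be the projection onto $B$ plus the basis vectors in $D$. By the degree bound, $P|_S$ is an integer combination of the $P\circ\pi_D$ with $|D|\le d$.

Fix $S_0\supseteq B$ with $\dim S_0/B=d$, and list the finite set $A|_{S_0}$ as $(\kappa_l)$. We have shown that $A$ is topologically generated by the polynomials $\kappa_l\circ\varphi$, where $\varphi:V\to S_0$ fixes $B$. Choose a large $N$ and a surjection $\pi:\mathbb F^N\to S_0$. Send the letter $(l,\xi)$ to $\kappa_l\circ\pi\xi$ if $\pi\xi$ fixes $B$, and to $0$ otherwise. ∎

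**Proposition 9.** *Let a $G_B$-system $X$ contain a copy $Z$ of $Y_0$. Every equivariant random polynomial $T:V^s\to\mathbb F_p$ of bounded degree in $X$ is measurable with respect to an enlargement of $Z$.*

By iteration, the same holds for countably many polynomials. With $B=0$, this is Theorem 5 for $j=0$.

*Proof.* Induct on the degree $d$. If $d=0$, then $T$ is invariant, and its conditional law given $Z$ is invariant. Realize that law using a fresh invariant uniform variable.

Let $d\ge1$. Build systems $X_n\supseteq Z_n$, starting from $X\supseteq Z$. At stage $n$, add a countably infinite-dimensional space $C_n$ of constants. Then choose an enlargement $Z_{n+1}$ containing:

- $Z_n(V\oplus C_n)$, by repeated use of (1);
- $\mathcal F_B(X_n)$, by the case $d=0$;
- all derivatives $x\mapsto T(x+c)-T(x)$ with $c\in C_n^s$, by induction.

Let $Z_\infty$ be the union. Regard $T$ as a random linear functional on $M=\mathbb F_p[V^s]/\mathfrak i^{d+1}$. Fix $m\in M$ and put $f=e(T(m))$.

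We use the derivative argument of Bogdanov and Viola [BV]. Let $\varphi$ be a bounded local variable of $Z_n$, and choose $S$ so that $f$ and $\varphi$ are $\mathcal F_S$-measurable. Translate $f\varphi$ by injections $S/B\to C_n$ with independent images. By Lemma 4, the averages of the translates converge to $\mathbb E(f\varphi\mid\mathcal F_B)$. Each translate is $f$ times a $Z_{n+1}$-measurable variable. Hence $f$ is $Z_{n+1}$-measurable on the event $\{\mathbb E(f\varphi\mid\mathcal F_B)\ne0\}$.

Let $\varphi$ run through a countable dense set, for every $n$. We obtain an invariant event $\Omega_m\in Z_\infty$ on which $f$ is $Z_\infty$-measurable, and off which $\mathbb E(f\mid Z_\infty)=0$.

The random set $N=\{m:\Omega_m\text{ occurs}\}$ is a submodule. By noetherianity it has countably many possible values. On the event that it takes a given value, $T|_N$ is a module map into $\operatorname{Loc}(Z_\infty,\mathbb F_p)$. Apply Proposition 7(a) to $M/N$ on each of these events. It extends $T|_N$ to an equivariant functional $v$ on $M$, measurable in $Z_\infty\times Z'$, where $Z'$ is a copy independent of everything so far.

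Given $Z_\infty\times Z'$, the functional $T-v$ lies in $N^\perp$, and all its nontrivial Fourier coefficients vanish. So it is conditionally Haar on $N^\perp$. Lemma 8 realizes it from one more copy. ∎

## 5. Integration

Fix $W$, and let $R=\mathbb Z[\Gamma]$ with $\Gamma=\operatorname{Hom}(W,V)$. For $U\subseteq W$, let $I_U$ be the ideal generated by the elements $[h]-1$ with $h|_U=0$.

An inverse system $(A_t)$ is *null* if for each $t$ some map $A_{t'}\to A_t$ is zero. Null systems are closed under subquotients and extensions. Two descending sequences of ideals are *equivalent* if each term of either contains a term of the other.

**Lemma 10.** *For $n,s\ge1$, the system $\operatorname{Tor}^R_n(R/I_U^t,R/I_{U'}^s)$ is null in $t$.*

*Proof.* Let $H=\operatorname{Hom}(W/U,V)$ and $H'=\operatorname{Hom}(W/(U+U'),V)$. Over $\mathbb Z[H]$, each $I_{U'}^a/I_{U'}^{a+1}$ is a direct sum of copies of $\mathbb Z[H/H']$ or of $\mathbb F_p[H/H']$. So it suffices to treat $\operatorname{Tor}_n^{\mathbb Z[H]}(\mathbb Z[H]/\mathfrak i^t,\cdot)$ on these two modules. Choose an $\mathbb F_p$-basis $(h_\alpha)$ of $H$ extending one of $H'$, and put $y_\alpha=[h_\alpha]-1$.

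First, *the $p$-torsion of $\mathbb Z[H]/\mathfrak i^t$ is null.* The monomials $y^e$ with all exponents below $p$ form a basis. Give $p^my^e$ the weight $|e|+m(p-1)$. Reduction by $(1+y_\alpha)^p=1$ does not decrease weight. So $\mathfrak i^{t'}$ lies in the span of the terms of weight at least $t'$ with $e\ne0$. Also $py_\alpha\in\mathfrak i^2$. Hence $pa\in\mathfrak i^{(t+1)(p-1)}$ implies $a\in\mathfrak i^t$.

Second, *$H_n(H';\mathbb F_p[H]/\mathfrak i^t)$ is null for $n\ge1$.* The ring $\mathbb F_p[H]=\mathbb F_p[y_\alpha]/(y_\alpha^p)$ is graded. The tensor product of the periodic resolutions resolves $\mathbb F_p$ over $\mathbb F_p[H']$, and its $n$th term is generated in degrees at most $pn$. So this homology lives in degrees below $t+pn$. It embeds in $H_{n-1}(H';\mathfrak i^t)$, so it lives in degrees at least $t$. The transition map is therefore zero for $t'\ge t+pn$.

These two facts show that multiplication by $p$ has null cokernel on $A_t=H_n(H';\mathbb Z[H]/\mathfrak i^t)$. Each $A_t$ is killed by a power of $p$, since $p$ kills $H_n(H';\mathbb Z)$ and each $\mathfrak i^a/\mathfrak i^{a+1}$ with $a\geq1$. Thus $(A_t)$ is null. This treats $\mathbb Z[H/H']$.

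For $\mathbb F_p[H/H']$, use the long exact sequence of multiplication by $p$. When $n=1$, also apply the first fact to $H/H'$. ∎

**Lemma 11.** *Let $I_i=I_{U_i}$ and $J_t=\bigcap_{i\le r}I_i^t$. Then $(J_t)$ is equivalent to $(\prod_iI_i^t)$. Moreover, for $n\ge1$ and $\mathbf Y$ as in Proposition 7,*
$$\varinjlim_t\operatorname{Ext}_G^n(R/J_t,\operatorname{Loc}(\mathbf Y,\mathbb T))=0.$$

*Proof.* Induct on $r$, proving also that Lemma 10 holds with $J_t$ in place of $I_U^t$.

For $r=1$, write $W=U\oplus\mathbb F^s$. Then
$$R/I_U^t=\bigoplus_{a\in\operatorname{Hom}(U,V)}\mathbb Z[V^s]/\mathfrak i^t .$$
This is a finite sum of modules induced from the groups $G_{a(U)}$. Apply Shapiro's lemma and Proposition 7(b).

For $r>1$, let $\mathfrak a_t=\bigcap_{i<r}I_i^t$. Recall that $\operatorname{Tor}_1(R/\mathfrak a,R/\mathfrak b)=(\mathfrak a\cap\mathfrak b)/\mathfrak{ab}$. By induction, $\mathfrak a_{t'}\cap I_r^t\subseteq\mathfrak a_tI_r^t$ for large $t'$. This proves the equivalence.

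Next,
$$\prod_{i<r}(I_i+I_r)^{2t}\subseteq\mathfrak a_t+I_r^t\subseteq\bigcap_{i<r}(I_i+I_r)^t,$$
and $I_i+I_r=I_{U_i\cap U_r}$. By induction the outer sequences are equivalent, so both vanishing statements hold for $\mathfrak a_t+I_r^t$. They pass to $J_t$ through the exact sequence
$$0\to R/J_t\to R/\mathfrak a_t\oplus R/I_r^t\to R/(\mathfrak a_t+I_r^t)\to0.\qquad∎$$

**From now on, fix $j\ge1$ and assume Theorem 5 for $j-1$.** Call a variable *structured* if the factor it generates has an extension in which it is measurable with respect to countably many arrays of type $j-1$. By amalgamation, the structured events form a factor. Adding constants to the arguments of an array preserves its type. So the translates of a structured variable in $X(V\oplus C)$ remain structured.

**Proposition 12.** *Suppose that all $\dim U_i<j$. If $\chi$ is unimodular and $\mathcal F_W$-measurable, and $\Delta_\Lambda\chi$ is structured, then $\chi$ is structured.*

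*Proof.* Write $\chi=e^{2\pi iu}$ with $u\in\mathbb T$. We first replace $u$ by an array defined on all of $\Gamma$.

Add constants $C$, with an isomorphism $c:W\to C$. Adjoin an independent uniform linear map $\varphi:V\to C$, and put
$$\tilde u(x)=u\big(c+(1-\varphi)x\big),\qquad x\in\Gamma.$$
The argument is always injective, since $V\oplus C=(1-\varphi)V\oplus C$. For injective $x$, we have $\tilde u(x)=u(x)$ on the event $\varphi x=c$, which has positive probability. Using countably many independent maps $\varphi$, it therefore suffices to show that $\tilde u$ is structured.

Extend $\tilde u$ linearly to $R$. The ideal $J=\prod_iI_i$ is spanned by the elements $[x]\prod_i([h_i]-1)$ in which the $h_i:W/U_i\to V$ are injective with independent images. To see this, write an arbitrary $h_i$ as a difference of two generic ones. On such an element, $\tilde u$ is the alternating sum of $u$ over one of finitely many generic cubes in $V\oplus C$, selected by $\varphi$. So all values of $\tilde u|_J$ are structured.

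By Theorem 5 for $j-1$, after an extension these values lie in a copy of $Y_{j-1}$. Adjoin independent copies to form $\mathbf Y$. By Lemma 11, $J$ contains some $J_t$. After increasing $t$, the same lemma extends $\tilde u|_{J_t}$ to a module map $v:R\to\operatorname{Loc}(\mathbf Y,\mathbb T)$. The values of $v$ are structured.

Now $w=\tilde u-v$ is a random character of
$$R/J_t\subseteq\bigoplus_iR/I_i^t.$$
Extend it to the direct sum, choosing the extension by Haar measure on the coset of possible extensions. This is an invariant construction. It gives $w=\sum_iw_i$, where $w_i$ vanishes on $I_i^t$.

Split $W=U_i\oplus\mathbb F^s$ and write $x=(a,y)$. The array $w_i(a,0)$ is structured. The difference $w_i(a,y)-w_i(a,0)$ is polynomial in $y$. It is killed by $p^t$, because $pI_i\subseteq I_i^2$. Every function $\mathbb Z/p^t\to\mathbb F_p$ is polynomial, so the indicators of its values are arrays of type $j-1$. Thus each $w_i$ is structured. ∎

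## 6. Directional characteristic factors

Let $X$ be a $G$-system, and add a space $C$ of constants of uncountable dimension. Put $\mathcal X=\mathcal F_{W\oplus C}$. Each $h\in\operatorname{Hom}(W,C)$ acts on $\mathcal X$ by an operator $T_h$, induced by $w\mapsto w+h(w)$ and the identity on $C$.

Let $H_i=\operatorname{Hom}(W/U_i,C)$, $U_0=\bigcap_iU_i$ and $H=\sum_iH_i=\operatorname{Hom}(W/U_0,C)$. By Lemma 4, the $H_i$-invariant $\sigma$-algebra is $\mathcal F_{U_i\oplus C}$, and likewise for $H$.

Most choices of $h_i$ from large finite subgroups of the $H_i$ are generic over any given finite set of constants. So the law of a generic cube is Host's box measure for these subgroups. We use the following standard facts [Ho, TZ]. Each involves countably many functions, and so reduces to countable $C$.

**(Z1)** The two facets transverse to direction $i$ are conditionally independent copies over the $H_i$-invariant $\sigma$-algebra of a facet. Also $\|f\|_\Lambda^{2^r}$ is the average over $h\in H_i$ of $\|T_hf\cdot\bar f\|_{\Lambda\setminus i}^{2^{r-1}}$, and $\|f\|_\Lambda\ge|\mathbb Ef|$.

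**(Z2)** There is a $\sigma$-algebra $\mathcal Z_\Lambda$, invariant under all $T_h$ and increasing with $\Lambda$, such that $\|f\|_\Lambda=0$ exactly when $\mathbb E(f\mid\mathcal Z_\Lambda)=0$. An integral $\mathbb E\prod_\omega f_\omega(x_\omega)$ depends only on the $\mathbb E(f_\omega\mid\mathcal Z_\Lambda)$. The *dual functions* $\mathbb E(\prod_{\omega\ne0}f_\omega(x_\omega)\mid\mathcal X)$, with $x$ the inclusion of $W$, span a dense subspace of $L^2(\mathcal Z_\Lambda)$. Conditional expectation on $\mathcal Z_\Lambda$ commutes with conditional expectation on any $H$-invariant $\sigma$-algebra.

**(Z3)** (Concatenation, [TZ, Theorem 1.16].) $\mathcal Z_{(U_i)}\cap\mathcal Z_{(U'_l)}\subseteq\mathcal Z_{(U_i\cap U'_l)_{i,l}}$.

**Proposition 13.** *Let $r\ge2$ and $L=\bigvee_i\mathcal Z_{\Lambda\setminus i}$. Then $\mathcal Z=\mathcal Z_\Lambda$ is generated by $L$ and by unimodular functions $\chi$ for which $\Delta_\Lambda\chi$ is measurable with respect to $\mathcal B=\bigvee_\omega L(x_\omega)$.*

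*Proof.* Note that $L$ contains all $H$-invariant events.

**Step 1: finite-rank modules.** Let $f\neq0$ be bounded and $\mathcal Z$-measurable. Since $\|f\|_\Lambda>0$, (Z1) and (Z2) show that $\|\mathbb E(T_hf\cdot\bar f\mid L)\|_2^2$ has positive average over $H_i$. Equivalently, the $H_i$-average of $f\otimes\bar f$ on the relative square $\mathcal Z\times_L\mathcal Z$ is nonzero.

Any nonzero bounded positive semidefinite kernel $\kappa$ over $L$ dominates a positive multiple of some such $f\otimes\bar f$: take $f=\kappa\varphi\ne0$ with $\varphi$ bounded, and use Cauchy–Schwarz. So averaging over $H_i$ never kills such a kernel. Averaging successively over $H_1,\dots,H_r$ shows that the $H$-average of $f\otimes\bar f$ is nonzero.

Thus $\mathcal Z$ has no nonzero bounded function that is weakly mixing over $L$. We apply the Furstenberg–Zimmer dichotomy, which holds for arbitrary groups and probability spaces [EHK, J]. It says that $L^2(\mathcal Z)$ is then the closed span of the $H$-invariant $L$-modules of finite rank.

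Fix such a module, and work on an $H$-invariant event where its rank is $d$. A conditionally orthonormal basis gives a column vector $\Phi$ with
$$\mathbb E(\Phi\Phi^*\mid L)=1,\qquad T_h\Phi=\sigma_h\Phi,$$
where $\sigma_h=\mathbb E((T_h\Phi)\Phi^*\mid L)$ is an $L$-measurable unitary cocycle.

**Step 2: the cocycle is a coboundary in $\mathcal X$.** Let $\Phi$ use only a countable space $C_0$ of constants. Then $\sigma_h$ is fixed by every automorphism of $C$ that fixes $C_0+h(W)$. By Lemma 4, it uses only these constants.

Write $W=U_0\oplus W_1$, and let $\iota$ be the inclusion of $W$. Consider maps $W\to V\oplus C$ that fix $U_0$. Call a family of them *generic* if their restrictions to $W_1$ are injective with independent images modulo $U_0\oplus C_0$.

By symmetry, $\sigma(\iota+h,\iota)=\sigma_h$ extends to an equivariant array $\sigma(x',x)$ on all generic pairs. The cocycle identity gives
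$$\sigma(x'',x')\sigma(x',x)=\sigma(x'',x)$$
on one generic triple, and hence on all of them.

Let $x_0$ fix $U_0$ and embed $W_1$ in $C$, independently of $C_0$. Put $\Psi=\sigma(\iota,x_0)$, which is $\mathcal X$-measurable. Then $T_h\Psi=\sigma_h\Psi$ for generic $h$. The $h$ satisfying this identity form a subgroup, so it holds on all of $H$. It follows that $v=\Psi^{-1}\Phi$ is $H$-invariant.

**Step 3: a compact group.** Let $\nu$ be the conditional law of $\Psi$ given $L$. The random measure $\kappa=\Psi^{-1}\nu$ is $H$-invariant, hence $L$-measurable. So $\psi^{-1}\nu=\kappa$ for $\nu$-almost every $\psi$. Consequently $\kappa$ is invariant under left translation by $\kappa$-almost every element. It is therefore Haar measure on a closed subgroup $\mathcal K\le U(d)$, which is an $H$-invariant random group.

For any $H$-invariant measurable choice $k\in\mathcal K$, the substitution $\Psi\mapsto\Psi k$ defines an automorphism $R_k$ of the $\sigma$-algebra generated by $L$ and $\Psi$. It fixes $L$ and commutes with $H$.

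**Step 4: the group is abelian.** We use the commutator argument of Host and Kra [HK]. By (Z2), applying $R_k$ at one vertex of a facet preserves the law of that facet. This operation commutes with $H$. By (Z1), applying $R_k$ at both ends of an edge therefore preserves the law of the cube.

Take two edges that meet only at $0$. Then any commutator $R_c$, applied at $0$ alone, preserves the law of the cube. So the entries of $R_c\Phi-\Phi$ have zero seminorm and are orthogonal to $L^2(\mathcal Z)$. Since $\Phi$ is $\mathcal Z$-measurable and $R_c$ is an isometry, $R_c\Phi=\Phi$. That is, $cv=v$.

Using a countable dense family of measurable choices, we see that $[\mathcal K,\mathcal K]$ fixes $v$. Being normal, it fixes every vector in $\mathcal Kv$. These vectors span $\mathbb C^d$, since $\mathbb E(\Phi\Phi^*\mid L)=1$. So $\mathcal K$ is abelian.

Choose an $H$-invariant orthonormal basis $(e_a)$ of eigenvectors of $\mathcal K$. The line through $\Psi e_a$ is $L$-measurable. So $\Psi e_a=\chi_ab_a$, where $b_a$ is an $L$-measurable unit vector and $|\chi_a|=1$. Then
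$$T_h\chi_a/\chi_a\ \text{ is $L$-measurable for every }h\in H. \tag{5}$$
We have $\Phi=\sum_av_a\chi_ab_a$, and every $v_a\ne0$ because $\mathcal Kv$ spans. Thus the $\chi_a$ are $\mathcal Z$-measurable and generate $\Phi$ over $L$. Extend them by $1$ off the event on which we have been working.

**Step 5: the derivative.** Let $\chi=\chi_a$, and let $\Omega=\{|\mathbb E(\Delta_\Lambda\chi\mid\mathcal B)|=1\}$. This is the largest $\mathcal B$-event on which $\Delta_\Lambda\chi$ is $\mathcal B$-measurable.

Let $S$ be the span of the cube. A translation by an element of $\operatorname{Hom}(S/U_0,C)$ moves each vertex by an element of $H$. By (5), it preserves $\Omega$. Hence $\Omega\in\mathcal F_{U_0\oplus C}$.

Write $\Delta_\Lambda\chi=F/F'$, with one factor for each facet transverse to direction $r$. By (5) and the mean ergodic theorem, the $H_r$-average of $F$ is $F^*=bF$, with $b$ measurable in $\mathcal B$. By (Z1), $bF=b'F'$, where $b'$ is the copy of $b$ on the other facet. So $\{F^*\ne0\}\subseteq\Omega$, and
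$$\|\chi1_{\Omega^c}\|_\Lambda^{2^r}=\mathbb E\,|F^*|^21_{\Omega^c}=0.$$
Since $\chi1_{\Omega^c}$ is $\mathcal Z$-measurable, $\Omega^c$ is null. ∎

**Corollary 14.** *If all $\dim U_i<j$, every $\mathcal Z_\Lambda$-measurable variable is structured.*

*Proof.* Induct on $r$. For $r=1$ we have $\mathcal Z_\Lambda=\mathcal F_{U_1\oplus C}$, and the claim is immediate. For $r\ge2$, $L$ is structured by induction, and hence so is $\mathcal B$. Apply Propositions 13 and 12 in the $G$-system $X(V\oplus C)$. ∎

## 7. Completion of the proof

A *phase attached to $U$* is a variable $e(P)$, where $P$ is a finite linear combination of values $T(a;x)$ of arrays of any type, with all entries of $a$ in $U$.

**Lemma 15.** *Let $\psi$ be a product of phases attached to $U_1,\dots,U_m$. Take $W$ large enough to contain all the indices involved.*

(a) *If $\Lambda$ repeats each $U_i$ often enough, then $\psi$ is $\mathcal Z_\Lambda$-measurable, and $|\mathbb Ef\psi|\le\|f\|_\Lambda$ for bounded $\mathcal F_W$-measurable $f$.*

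(b) *Let $f$ be bounded and $\mathcal F_W$-measurable in a copy of some $Y_k$, $k\le\infty$. Let $\mathcal G$ be generated by those $g_U$ of this copy for which $U$ lies in some $U_i$. Then $\|f-\mathbb E(f\mid\mathcal G)\|_\Lambda=0$ for every list $\Lambda$ of the $U_i$. In particular, $\mathbb Ef\psi=\mathbb E[\mathbb E(f\mid\mathcal G)\psi]$.*

*Proof.* (a) Enough repetitions give $\Delta_\Lambda\psi=1$. This exhibits $\bar\psi$ as a dual function and shows that $\|f\psi\|_\Lambda=\|f\|_\Lambda$.

(b) For $\omega\ne0$, the space $x_\omega(W)\cap W$ lies in some $U_i$. So the remaining variables $g_U$ with $U\subseteq W$ occur only at the vertex $0$. Integrate them out, and then apply (a). ∎

**Proof of Theorem 5.** The case $j=0$ is Proposition 9. Let $j\ge1$. We may assume that the system $X$ is generated by arrays of type $j$, including the standard generators of $Y$. Let $Y^-=(g_U)_{\dim U<j}$.

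*Absorbing the lower-dimensional structure.* Consider the dual functions of local variables of $X$, for lists of subspaces of dimension less than $j$. They belong to $X$, and they are structured by Corollary 14. By the induction hypothesis, they lie in an enlargement of $Y^-$. Adjoin this enlargement to $X$ and repeat.

In the limit we obtain an enlargement $\tilde Y^-=(\tilde g_U)_{\dim U<j}$ of $Y^-$ and a system $\tilde X=X\vee\tilde Y^-$. Dual functions depend continuously in $L^2$ on their bounded arguments. Hence:

> $(*)$ Every dual function of local variables of $\tilde X$, for a list of subspaces of dimension less than $j$, is $\tilde Y^-$-measurable.

Add the standard generators of $\tilde Y^-$ to our arrays. For $\dim U=j$, let $\mathcal P_U$ be generated by their values $T(a;x)$ with $a\in U^j$. The $\mathcal P_U$ generate $\tilde X$, and the phases formed from these values span a dense subspace of $L^2(\mathcal P_U)$.

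*The $\mathcal P_U$ are conditionally independent over $\tilde Y^-$.* Let $f_0$ be such a phase in $\mathcal P_U$, and put $f=f_0-\mathbb E(f_0\mid\tilde Y^-)$. Let $\psi$ be a product of such phases attached to $j$-dimensional spaces $U_i\ne U$. Choose $\Lambda$ for $\psi$, and $\Lambda_0=(U,\dots,U)$ for $f_0$, as in Lemma 15(a).

By the last assertion of (Z2), $f$ is $\mathcal Z_{\Lambda_0}$-measurable. Let $D$ be the dual function of $f$ for $\Lambda$, so that $\mathbb EfD=\|f\|_\Lambda^{2^r}$. It is a limit of averages of products of translates of $f$ and $\bar f$. So, by (Z3), it is measurable in
$$\mathcal Z_{\Lambda_0}\cap\mathcal Z_\Lambda\subseteq\mathcal Z_{\Lambda'},$$
where $\Lambda'$ lists the spaces $U\cap U_i$, with repetitions.

These spaces have dimension less than $j$. By $(*)$, $f$ is orthogonal to its own dual function for $\Lambda'$, so $\|f\|_{\Lambda'}=0$. Hence $\mathbb EfD=0$, that is, $\|f\|_\Lambda=0$. Lemma 15(a) now gives $\mathbb Ef\psi=0$.

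The $\mathcal P_{U'}$ with $U'\ne U$ generate a $\sigma$-algebra containing $\tilde Y^-$. We have shown that $\mathcal P_U$ is conditionally independent of this $\sigma$-algebra over $\tilde Y^-$, as required.

*The conditional laws.* Lemma 15(b), applied to $\tilde Y^-$, shows that the conditional law of $\mathcal P_U$ given $\tilde Y^-$ depends only on $(\tilde g_{U'})_{U'\subsetneq U}$. Applied to $Y$, it shows that $(g_U)_{\dim U=j}$ is independent of $\tilde Y^-$.

Each $g_U$ is $\mathcal P_U$-measurable. So the $\mathcal P_U$ remain conditionally independent given $Y\vee\tilde Y^-$, and the conditional law of $\mathcal P_U$ depends only on
$$Z_U=\big((\tilde g_{U'})_{U'\subsetneq U},\,g_U\big).$$
As a $G_U$-system, $Z_U$ is a copy of $Y_0$, and $\mathcal P_U$ is generated by random polynomials.

*Realizing these laws.* Fix one $U$ of dimension $j$. By Proposition 9, the conditional law of $\mathcal P_U$ is realized by a $G_U$-equivariant function $\Theta(Z_U,g'_U)$, where $g'_U$ is an independent Haar element.

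For every $j$-dimensional $U'$, take an independent Haar element $g'_{U'}$ and an independent uniform isomorphism $U\to U'$. Extend the isomorphism to an element of $G$ and use it to transport $\Theta$ to $U'$. By equivariance, the result does not depend on the extension.

The resulting family is $G$-equivariant. Given $Y\vee\tilde Y^-$, its members are independent and have the correct laws. By (K3), the random isomorphisms can be read from further Haar elements attached to the spaces $U'$. So $\tilde X$ is isomorphic over $Y$ to a factor of $Y\times Y_j$. This proves Theorem 5, and with it Theorem 1 and Corollary 2. ∎

**Proof of Corollary 3.** Realize $f$ in $Y_\infty$. By Lemma 15(b), $\mathbb E(f\mid\mathcal G)\ne0$. By (K1), this is a function of the $g_U|_W$ with $U$ contained in some $U_i$. So $f$ correlates with a product of phases $e(F_U(g_U|_W))$, with each $F_U$ locally constant. By (K2), the function $x\mapsto F_U(x^*g_{x(U)})$ is polynomial of bounded degree on the cosets of $\operatorname{Hom}(W/U,V)$. Group these functions according to a space $U_i$ containing $U$. ∎
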